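\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\Th}{Th}

\def\sig{{\sigma}}
\def\gam{{\gamma}}
\def\Gam{{\Gamma}}
\def\Del{{\Delta}}
\def\Sig{{\Sigma}}
\def\vphi{{\varphi}}
\def\lrar{\longrightarrow}
\def\sm{\setminus}

\title{The Evasiveness Conjecture for Primitive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the evasiveness conjecture for monotone Boolean functions fails for primitive permutation groups, even in its weak linear form: there are non-constant monotone functions of $N$ variables with a primitive group of symmetries which can be evaluated with $N^{1-\delta}$ queries. Among the five O'Nan--Scott types, the conjecture holds for the affine type and for no other. It also fails for every primitive action of a large symmetric or alternating group, with the possible exception of the actions on subsets and on partitions.
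\end{abstract}

\tableofcontents

\section{Introduction}

A finite group acting on a finite tree has a fixed point, but a finite group acting on a finite contractible complex need not have one. Fixed point theorems are the main source of exact lower bounds for the query complexity of functions with many symmetries. In this paper we go in the opposite direction, and turn a single fixed point free action of $A_5$ into query algorithms. We will use the following terminology:

\begin{define}
Let $V$ be a set of size $N \geq 1$ and let $f:\{0,1\}^V \lrar \{0,1\}$. The \textbf{decision tree complexity} $D(f)$ is the least $d$ such that $f(x)$ can always be determined by adaptively querying at most $d$ coordinates of $x$. We say that $f$ is \textbf{evasive} if $D(f) = N$. If $\Gam$ is a transitive permutation group on $V$ we write $D(\Gam)$ for the minimum of $D(f)$ over all non-constant monotone $\Gam$-invariant functions $f$.
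\end{define}

The \textbf{evasiveness conjecture} asserts that $D(\Gam) = N$ (see~\cite{kss}, \cite{lutz} and the survey~\cite{bmz}), and its weak form asserts that $D(\Gam) \geq cN$ for an absolute constant $c>0$. Rivest and Vuillemin~\cite{rv} proved the conjecture when $N$ is a prime power. Kahn, Saks and Sturtevant~\cite{kss} observed that a non-evasive monotone function gives rise to a collapsible complex, and deduced further cases from fixed point theorems. Oliver showed that acyclicity alone does not suffice for such an argument (see~\cite{kss}, \cite{lutz}), and Illies~\cite{illies} showed that monotonicity cannot be weakened to $f(0,\dots,0) \neq f(1,\dots,1)$.

The motivating examples are properties of graphs and of uniform hypergraphs. In these examples the group is, with trivial exceptions, \textbf{primitive}: it preserves no non-trivial partition of the variables. There is a good deal of evidence for the conjecture in the primitive case. By the O'Nan--Scott theorem~\cite{lps} a primitive group is of affine, almost simple, simple diagonal, product or twisted wreath type. The affine type is covered by~\cite{rv}. The weak form is known for graph properties~\cite{rv} and for properties of $3$-uniform hypergraphs~\cite{kqs}. Black~\cite{black} extended it to $k$-uniform hypergraphs for each fixed $k$, and then to primitive groups of very large order.

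This suggests asking whether primitivity forces evasiveness, or at least a linear lower bound. Our main result shows that it forces neither:

\begin{thm}\label{t:main}
There is a constant $\delta > 0$ such that the following hold. In each statement $N$ denotes the degree of $\Gam$.
\begin{enumerate}
\item
There are infinitely many primitive groups $\Gam$ of simple diagonal type, and infinitely many of twisted wreath type, with $D(\Gam) \leq N^{1-\delta}$.
\item
Let $n$ be sufficiently large and let $\Gam$ be $S_n$ or $A_n$ in a faithful primitive action. Assume that this is not an action on subsets or on partitions of $\{1,\dots,n\}$. Then $D(\Gam) \leq 2^{-\delta n}N$.
\item
The infimum of $D(\Gam)/N$ over the primitive groups of a given O'Nan--Scott type is $1$ for the affine type and $0$ for each of the other four types.
\end{enumerate}
\end{thm}

\begin{rem}
The exponent in (1) cannot be taken below $2/3$, since the work of O'Donnell, Saks, Schramm and Servedio~\cite{osss} gives $D(\Gam) = \Omega(N^{2/3})$ for all transitive groups. The value of $\delta$ provided by our proof is extremely small.
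\end{rem}

\begin{rem}
Our method requires the point stabilizers to be small. In particular it does not decide the Aanderaa--Karp--Rosenberg conjecture, which concerns the action of $S_n$ on $2$-element subsets.
\end{rem}

Here is the plan of the paper. In \S~\ref{s:expansions} we translate between monotone functions and simplicial complexes and collect what we need about elementary expansions. In \S~\ref{s:blow-ups} we show that an elementary expansion which destroys the symmetry of a complex can be simulated, on a larger vertex set, by a modification which preserves it. This yields a non-evasive function invariant under the regular action of a power of $A_5$. In \S~\ref{s:primitive} we deduce an upper bound on $D(\Gam)$ for every transitive group containing a large power of $A_5$, and use it to prove Theorem~\ref{t:main}.

\section{Decision trees and elementary expansions}\label{s:expansions}

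The material in this section is standard and goes back to~\cite{kss}. We include it in order to fix our conventions.

A \textbf{complex} on a non-empty finite set $V$ is a family $\Del$ of subsets of $V$, called \textbf{faces}, which is closed under taking subsets. We do not require singletons to be faces, and we allow the \textbf{void} complex, which has no faces at all. The complex of all subsets of $V$ is denoted by $2^V$. We say that $\Del$ is \textbf{non-trivial} if $\emptyset \in \Del$ and $V \notin \Del$.

Identify $\{0,1\}^V$ with the set of subsets of $V$, and let $f_\Del$ be the function which is $0$ on the faces of $\Del$ and $1$ elsewhere. Then $\Del \mapsto f_\Del$ is a bijection between complexes and monotone functions, under which non-trivial complexes correspond to non-constant functions. We call $\Del$ \textbf{non-evasive} if $D(f_\Del) < |V|$. In other words, there is a strategy which decides whether an unknown set $S$ is a face by asking questions of the form ``is $v \in S$?'', and which always leaves some $v$ unqueried. With this convention the void complex and $2^V$ are non-evasive.

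\begin{define}
Let $\Del \subseteq \Del'$ be complexes on $V$. We say that $\Del'$ is obtained from $\Del$ by the \textbf{elementary expansion} $(\sig,b)$ if $b \in V \sm \sig$ and
$$ \Del' \sm \Del = \{\sig,\sig \cup \{b\}\} .$$
We write $\Del \nearrow \Del'$ if $\Del'$ is obtained from $\Del$ by a finite sequence of elementary expansions. A non-void complex is \textbf{collapsible} if the void complex expands to it.
\end{define}

The \textbf{Alexander dual} of $\Del$ is the complex
$$ \Del^\vee = \{V \sm S \;|\; S \notin \Del\} .$$
It has the same symmetries as $\Del$, and it is non-trivial if and only if $\Del$ is.

\begin{lem}\label{l:basic}
Let $\Del$ be a complex on $V$.
\begin{enumerate}
\item If $\Del$ is collapsible then $\Del^\vee \nearrow 2^V$.
\item If $\Del$ is non-evasive then $\Del \nearrow 2^V$.
\end{enumerate}
\end{lem}
\begin{proof}
If $Z'$ is obtained from $Z$ by the expansion $(\sig,b)$ then $Z^\vee$ is obtained from $(Z')^\vee$ by the expansion $(V \sm (\sig \cup \{b\}),b)$. The dual of the void complex is $2^V$, and so (1) follows.

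We prove (2) by induction on $|V|$. There is nothing to prove if $\Del = 2^V$. If $\Del$ is void we fix $b \in V$ and perform the expansions $(\sig,b)$ for all $\sig \subseteq V \sm \{b\}$, in order of increasing size. Otherwise $f_\Del$ is non-constant, and so $|V| \geq 2$. Let $v$ be the first query of an optimal strategy. The two complexes
$$ \{S \subseteq V \sm \{v\} \;|\; S \in \Del\}, \qquad \{S \subseteq V \sm \{v\} \;|\; S \cup \{v\} \in \Del\} $$
are non-evasive on $V \sm \{v\}$, and hence both expand to $2^{V \sm \{v\}}$. We apply to $\Del$ the expansions of the first complex, followed by those of the second with $v$ added to each $\sig$.
\end{proof}

\section{Blow-ups and non-evasive complexes on powers of \texorpdfstring{$A_5$}{A5}}\label{s:blow-ups}

From now on we write $T = A_5$. If $G$ is a finite group then an \textbf{invariant complex on $G$} is a complex on the set $G$ which is invariant under left translations. The goal of this section is to construct a non-trivial non-evasive invariant complex on a direct power of $T$ (Theorem~\ref{t:core}). We will rely on two known results.

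\begin{thm}[Oliver, see~\cite{kss} and~\cite{lutz}]\label{t:oliver}
There is an $11$-dimensional $\mathbb{Z}$-acyclic simplicial complex with $60$ vertices on which $A_5$ acts vertex-transitively.
\end{thm}

The second result was conjectured by Oliver. It concerns products of simplicial complexes with their product cell structure, which is not subdivided. An elementary collapse of such a cell complex removes two non-empty cells $c \subset d$, where $d$ is the only cell properly containing $c$. The complex is collapsible if a sequence of elementary collapses reduces it to a vertex.

\begin{thm}[Adiprasito, Benedetti~\cite{ab}]\label{t:ab}
Let $K$ be a finite contractible simplicial complex and let $I$ be a $1$-simplex. Then $K \times I^q$ is collapsible for some $q \geq 0$.
\end{thm}

In order to return from products to simplicial complexes we will use the following construction.

\begin{define}
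Let $K$ be a complex on $A$, let $R$ be a non-empty finite set and let $\pi: A \times R \lrar A$ be the projection. The \textbf{blow-up} of $K$ by $R$ is the complex
$$ K[R] = \{S \subseteq A \times R \;|\; \pi(S) \in K\} .$$
\end{define}

More generally, if $X$ is a subcomplex of a finite product of finite simplicial complexes, we let $\Th(X)$ be the complex whose faces are the sets of vertices contained in a common cell of $X$. If $Y$ is a product of simplices with vertex set $R$ then $\Th(K \times Y) = K[R]$.

\begin{lem}\label{l:thick}
If $X$ is collapsible then so is $\Th(X)$.
\end{lem}
\begin{proof}
The claim is clear when $X$ is a vertex. It is therefore enough to show that $\Th(X') \nearrow \Th(X)$ when $X'$ is obtained from $X$ by an elementary collapse of cells $c \subset d$.

The vertex set of $d$ is a product $W = C_1 \times \dots \times C_k$. After reordering the factors, the facet $c$ is obtained by removing an element $e$ from $C_1$, where $|C_1| \geq 2$. Let $\Theta$ be the complex on $W$ consisting of the sets which lie in some facet of $d$ other than $c$. Then
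$$ \Th(X) = \Th(X') \cup 2^W, \qquad \Th(X') \cap 2^W = \Theta .$$
Hence by Lemma~\ref{l:basic}(2) it suffices to check that $\Theta$ is non-evasive.

A set $S \subseteq W$ lies in $\Theta$ if and only if its projection to $C_1$ misses an element other than $e$, or its projection to some $C_i$ with $i > 1$ is not onto. Query all the points of $W$ whose first coordinate is not $e$. If none of them is in $S$ then $S \in \Theta$ and we stop. If $(x_1,x_2,\dots,x_k)$ is found to be in $S$ then the answer does not depend on whether $(e,x_2,\dots,x_k) \in S$, and we never need to query this point.
\end{proof}

\begin{prop}\label{p:start}
There is a non-trivial invariant complex $\Del$ on a direct power $G$ of $T$ such that $\Del \nearrow 2^G$ and every subset of $G$ with at most $3$ elements is a face of $\Del$.
\end{prop}
\begin{proof}
The action in Theorem~\ref{t:oliver} is regular on the vertices, so we can view Oliver's complex as a non-trivial invariant complex on $T$. Let $K$ be its Alexander dual. Then $K$ is $\mathbb{Z}$-acyclic by Alexander duality. It contains all the sets with at most $47$ elements and is therefore simply connected. It follows that $K$ is contractible.

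The product of a cell complex with a simplex collapses to its product with a vertex of that simplex. Hence Theorem~\ref{t:ab} provides a $q \geq 1$ such that $K \times Y$ is collapsible, where $Y$ is the product of $I^q$ and a simplex with $30^q$ vertices. Since $Y$ has $60^q$ vertices we can identify $\Th(K \times Y)$ with $K[T^q]$. This is a non-trivial invariant complex on $G = T \times T^q$, and it is collapsible by Lemma~\ref{l:thick}.

Let $\Del$ be the Alexander dual of $K[T^q]$. Then $\Del \nearrow 2^G$ by Lemma~\ref{l:basic}(1). A non-face of $\Del$ is the complement of a face of $K[T^q]$. Since $T \notin K$, it contains an entire fiber $\{a\} \times T^q$ and so has at least $60$ elements.
\end{proof}

The expansions in Proposition~\ref{p:start} do not respect the action of $G$. The next proposition allows us to perform any one of them without losing transitivity. The idea is to lift $\sig$ to a blow-up in such a way that the translates of the lift barely meet one another. A blow-up by itself would not help, since by a result of Barmak and Minian~\cite{bm} duplicating vertices has no effect on evasiveness.

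Given a complex $\Del'$ on $V$, a non-empty subset $\Sig \subseteq V$ and a subset $U \subseteq V \sm \Sig$, we will write
$$ \Del'_U = \{S \subseteq \Sig \;|\; U \cup S \in \Del'\} .$$
This complex on $\Sig$ describes the problem which remains once all the points outside $\Sig$ have been queried.

\begin{prop}\label{p:step}
Let $\Del$ be a non-trivial invariant complex on a direct power $G$ of $T$. Let $Z$ be obtained from $\Del$ by an elementary expansion $(\sig,b)$ with $|\sig| \geq 4$. Then there are a non-trivial invariant complex $\Del'$ on a direct power $G'$ of $T$ and an injective map of sets $\iota: G \lrar G'$, with image $\Sig$, such that:
\begin{enumerate}
\item $\Del'_\emptyset = \iota(Z)$.
\item For every non-empty $U \subseteq G' \sm \Sig$ the complex $\Del'_U$ is non-evasive.
\end{enumerate}
\end{prop}
\begin{proof}
Let $R = T^G$ be the group of all functions $G \lrar T$, let $G' = G \times R$ and let $\pi: G' \lrar G$ be the projection. Fix an element $t \in T$ of order $3$. For $a \in G$ let $r_a \in R$ be the function with value $t$ at $a$ and value $1$ elsewhere. We set $\iota(a) = (a,r_a)$ and $\Sig = \iota(G)$, so that $\Sig$ contains exactly one point of each fiber of $\pi$.

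We first claim that
\begin{equation}\label{e:sidon}
|\gam\Sig \cap \gam'\Sig| \leq 1 \quad \text{for all } \gam \neq \gam' \text{ in } G' .
\end{equation}
We may assume that $\gam' = 1$ and $\gam = (g,r) \neq 1$. Then $\gam\iota(a) \in \Sig$ if and only if $r = r_{ga}r_a^{-1}$. For $g = 1$ this would force $r = 1$, which is excluded. For $g \neq 1$ it identifies $a$ as the unique point at which $r$ takes the value $t^{-1}$. This proves~\eqref{e:sidon}.

For $\gam = (g,r) \in G'$ we now put
$$ \sig_\gam = \gam\iota(\sig), \qquad B_\gam = \{gb\} \times R, \qquad E_\gam = \{\sig_\gam \cup \beta \;|\; \beta \subseteq B_\gam\} ,$$
and we define
$$ \Del' = \Del[R] \cup \bigcup_{\gam \in G'} E_\gam .$$
Note that $\pi$ maps $\sig_\gam$ bijectively onto $g\sig$, which is not a face of $\Del$ and does not contain $gb$.

Let us check that $\Del'$ is a complex. A subset of $\sig_\gam \cup B_\gam$ which contains $\sig_\gam$ lies in $E_\gam$. Any other subset projects to a subset of $g(\sig \cup \{b\})$ not containing $g\sig$. Such a set is a face of $\Del$, because $Z$ is a complex and $\Del$ is invariant, and so our subset lies in $\Del[R]$. The complex $\Del'$ is invariant by construction. It is non-trivial, since $G' \notin \Del[R]$ and no member of $E_\gam$ contains a whole fiber over a point of $g\sig$.

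By~\eqref{e:sidon} we have $\sig_\gam \subseteq \Sig$ only for $\gam = 1$. Hence the faces of $\Del'$ inside $\Sig$ are those of $\iota(\Del)$ together with $\iota(\sig)$ and $\iota(\sig \cup \{b\})$. This is (1).

To prove (2), fix a non-empty $U \subseteq G' \sm \Sig$. Choose a point $u \in U$ and let $z = \iota(\pi(u)) \in \Sig$. Since $z$ and $u$ lie in the same fiber, the condition $U \cup S \in \Del[R]$ on a subset $S \subseteq \Sig$ does not depend on whether $z \in S$. It remains to account for the faces in the families $E_\gam$.

Call $\gam$ a \textbf{candidate} if
$$ \sig_\gam \sm \Sig \subseteq U \subseteq \sig_\gam \cup B_\gam .$$
A set of the form $U \cup S$ with $S \subseteq \Sig$ can lie in $E_\gam$ only if $\gam$ is a candidate. We claim that there is at most one candidate. Suppose that $\gam \neq \gam'$ are both candidates, where we may assume that $\gam \neq 1$. Then
$$ \sig_\gam \subseteq \Sig \cup \sig_{\gam'} \cup B_{\gam'} .$$
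The set $\sig_\gam$ meets each of $\Sig$ and $\sig_{\gam'}$ in at most one point by~\eqref{e:sidon}, and it meets the fiber $B_{\gam'}$ in at most one point because $\pi$ is injective on it. This contradicts $|\sig| \geq 4$.

If there is no candidate then membership in $\Del'_U$ does not depend on $z$, and we are done. So let $\gam = (g,r)$ be the unique candidate, and put $S_0 = \sig_\gam \cap \Sig$ and $w = \iota(gb)$. Then
\begin{equation}\label{e:fiber}
\Del'_U = \{S \subseteq \Sig \;|\; U \cup S \in \Del[R]\} \cup \{S_0, S_0 \cup \{w\}\} .
\end{equation}
If $w = z$ then once again membership does not depend on $z$. We may therefore assume that $w \neq z$.

We have $w \notin S_0$ because $gb \notin g\sig$. We also have $z \notin S_0$. Indeed, a point of $\sig_\gam$ is the only point of $\sig_\gam \cup B_\gam$ in its fiber, while the fiber of $z$ contains the point $u \neq z$ of $\sig_\gam \cup B_\gam$. Now query all the points of $\Sig$ except $z$ and $w$. There are two cases.
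\begin{itemize}
\item
Suppose that $S \sm \{z,w\} \neq S_0$. Then $S$ is neither of the two additional faces in~\eqref{e:fiber}, and so the answer does not depend on $z$. We query $w$ and stop.
\item
Suppose that $S \sm \{z,w\} = S_0$. In this case we query $z$. If $z \notin S$ then $S$ is one of the two additional faces. If $z \in S$ then $S$ is neither of them, and moreover $U \cup S \notin \Del[R]$ because $U \cup S$ contains $\sig_\gam$. Either way the answer is known without querying $w$.
\end{itemize}
In both cases some point of $\Sig$ is left unqueried, which proves (2).
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{t:core}
There is a non-trivial non-evasive invariant complex on a direct power of $T$.
\end{thm}
\begin{proof}
Consider the non-trivial invariant complexes on direct powers of $T$ which can be turned into a non-evasive complex by a sequence of elementary expansions
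$$ (\sig_1,b_1),\dots,(\sig_k,b_k), \qquad |\sig_i| \geq 4 .$$
The intermediate complexes and the final one need not be invariant or non-trivial. The complex of Proposition~\ref{p:start} is of this kind, since $2^G$ is non-evasive. Choose such a complex $\Del$ and such a sequence with $k$ minimal, and let $Z_k$ be the final complex. We need to show that $k = 0$.

Assume that $k \geq 1$ and apply Proposition~\ref{p:step} to $\Del$ and $(\sig_1,b_1)$. Whether a pair $(\sig,b)$ is an elementary expansion of a complex depends only on the faces contained in $\sig \cup \{b\}$. Hence by part (1) of that proposition
$$ (\iota(\sig_2),\iota(b_2)),\dots,(\iota(\sig_k),\iota(b_k)) $$
is a sequence of elementary expansions starting from $\Del'$. Let $Z'$ be the resulting complex. All the faces which were added lie inside $\Sig$, and so
$$ Z'_\emptyset = \iota(Z_k), \qquad Z'_U = \Del'_U \quad \text{for } \emptyset \neq U \subseteq G' \sm \Sig .$$
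Each of these complexes is non-evasive. It follows that $Z'$ is non-evasive: we query all the points outside $\Sig$, thereby finding $U$, and then follow the strategy for $Z'_U$. Thus $\Del'$ can be made non-evasive by $k-1$ expansions of the required kind, contradicting the choice of $k$.
\end{proof}

\section{Primitive groups}\label{s:primitive}

The group in Theorem~\ref{t:core} acts regularly and is very far from primitive. Indeed, our strategies made constant use of the blocks $\{a\} \times R$. To reach primitive groups we will superimpose many overlapping copies of one function. Each variable will then occur in several copies, so we first need to increase the saving from a single variable to almost all of them. This is done by the familiar device of composing a function with itself.

Fix a group $G = T^{\ell_0}$ and a complex $\Del$ on $G$ as in Theorem~\ref{t:core}. Put $m = |G|$ and define $\varepsilon > 0$ by
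$$ m^{-\varepsilon} = 1 - \frac{1}{m} .$$

\begin{lem}\label{l:compose}
For each $j \geq 0$ there is a non-constant monotone function $f_j$ on $\{0,1\}^{G^j}$ which is invariant under left translation by $G^j$ and satisfies $D(f_j) \leq (m-1)^j$.
\end{lem}
\begin{proof}
Let $f_0$ be the identity function of one variable. An input $x \in \{0,1\}^{G \times G^j}$ is a family of inputs $x_a \in \{0,1\}^{G^j}$ indexed by $a \in G$, and we set
$$ f_{j+1}(x) = f_\Del\left((f_j(x_a))_{a \in G}\right) .$$
This function is monotone and non-constant. It is invariant under the factor $G^j$ because $f_j$ is, and under the factor $G$ because $f_\Del$ is. To evaluate it we follow an optimal strategy for $f_\Del$, answering each of its at most $m-1$ queries by evaluating one copy of $f_j$.
\end{proof}

\begin{thm}\label{t:bound}
Let $\Gam$ be a transitive permutation group of degree $N$ whose point stabilizers have order $s$. If $\Gam$ has a subgroup isomorphic to $T^\ell$ then
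$$ D(\Gam) \leq 2s \cdot 60^{-\varepsilon\ell} \cdot N .$$
\end{thm}
\begin{proof}
Let $V$ be the set on which $\Gam$ acts. Then $\Gam$ acts on $\{0,1\}^V$ by $(\gam x)(v) = x(\gam^{-1}v)$. Put $j = \lfloor \ell/\ell_0 \rfloor$ and identify $G^j$ with a subgroup $H \subseteq \Gam$. Fix a point $v \in V$ and define
$$ f(x) = f_j\left((x(hv))_{h \in H}\right) .$$
The points $hv$ need not be distinct. The function $f$ is monotone and $H$-invariant, it takes the values $0$ and $1$ at the constant inputs $0$ and $1$ respectively, and $D(f) \leq (m-1)^j$. Since $f$ is $H$-invariant, the value $f(\gam^{-1}x)$ depends only on the coset $\gam H$. We may thus define
$$ F(x) = \bigwedge_{\gam H \in \Gam/H} f(\gam^{-1}x) .$$
This function is monotone, non-constant and $\Gam$-invariant. Evaluating its terms one after the other gives
$$ D(F) \leq \frac{|\Gam|}{m^j}(m-1)^j = sN m^{-\varepsilon j} .$$
Finally, $m^{j+1} \geq 60^\ell$ and $m^\varepsilon = m/(m-1) \leq 2$, so that $m^{-\varepsilon j} \leq 2 \cdot 60^{-\varepsilon\ell}$.
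\end{proof}

Note that Theorem~\ref{t:bound} places no condition on the way in which $T^\ell$ acts, nor on the blocks of $\Gam$. To apply it we need primitive groups which contain a large power of $T$ and have small point stabilizers. We will use the following two facts from group theory.

\begin{lem}[Scott~\cite{scott}]\label{l:scott}
Let $J$ be a finite set and let $M \subseteq T^J$ be a subgroup which projects onto each factor. Then there is a unique partition $J = J_1 \sqcup \dots \sqcup J_r$ such that $M = M_1 \times \dots \times M_r$, where $M_i \subseteq T^{J_i}$ projects isomorphically onto each factor of $T^{J_i}$.
\end{lem}

In particular, if such an $M$ is invariant under a group of automorphisms of $T^J$ which permutes the factors primitively, then either $M = T^J$ or $M \cong T$.

\begin{thm}[Mar\'oti~\cite{maroti}]\label{t:maroti}
A primitive subgroup of $S_n$ which does not contain $A_n$ has order less than $50\,n^{\sqrt{n}}$.
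\end{thm}

We now have everything we need for the main theorem.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We take $\delta = \varepsilon/2$.

We begin with the \textbf{simple diagonal} groups in (1). Let $p$ be a prime and let $\Gam = T^p \rtimes C_p$, where $C_p$ permutes the factors cyclically. We let $\Gam$ act on the cosets of $T \times C_p$, with $T$ embedded diagonally. A subgroup containing $T \times C_p$ has the form $M \rtimes C_p$, where $M \subseteq T^p$ is $C_p$-invariant and contains the diagonal. By Lemma~\ref{l:scott} the group $M$ is the diagonal or all of $T^p$. Hence the action is primitive, and it is of simple diagonal type. Here $N = 60^{p-1}$, $s = 60p$ and $\ell = p$. Theorem~\ref{t:bound} gives
$$ D(\Gam) \leq 120\,p\, N^{1-\varepsilon} ,$$
which is at most $N^{1-\delta}$ when $p$ is large.

Next we construct the \textbf{twisted wreath} groups in (1). This is a standard construction (see~\cite[\S 4.7]{dm}). Let $p \equiv \pm 1 \pmod{10}$ be a prime and let $P = \PSL_2(\mathbb{F}_p)$. By Dickson's classification of the subgroups of $P$ we can embed $T$ in $P$ as a maximal subgroup. Put $\ell = [P:T]$ and
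$$ B = \{\vphi: P \lrar T \;|\; \vphi(xt) = t^{-1}\vphi(x)t \text{ for all } x \in P,\ t \in T\} \cong T^\ell .$$
The group $P$ acts on $B$ by $(y\vphi)(x) = \vphi(y^{-1}x)$, and it permutes the factors as it permutes $P/T$, hence primitively. Let $\Gam = B \rtimes P$ act on the cosets of $P$.

To see that this action is primitive we must show that a $P$-invariant subgroup $M \neq 1$ of $B$ is all of $B$. The image of $M$ under $\vphi \mapsto \vphi(1)$ is non-trivial by $P$-invariance. It is normal in $T$, because $(t\vphi)(1) = t\vphi(1)t^{-1}$ for $t \in T$. Hence $M$ projects onto this factor, and therefore onto every factor. If $M \neq B$ then $M \cong T$ by Lemma~\ref{l:scott}. The homomorphism $P \lrar \Aut(M)$ is non-trivial on $T$, and so it is injective by the simplicity of $P$. This is impossible since $|P| > 120$. Thus $\Gam$ is primitive of twisted wreath type, with $N = 60^\ell$ and $s = 60\ell$. Theorem~\ref{t:bound} gives
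$$ D(\Gam) \leq 120\,\ell\, N^{1-\varepsilon} ,$$
which is at most $N^{1-\delta}$ when $p$ is large. This proves (1).

Now let $\Gam$ be as in (2) and let $M$ be a point stabilizer, so that $M$ is a maximal subgroup of $\Gam$. If $M$ were intransitive or imprimitive on $\{1,\dots,n\}$ then by maximality it would be the full stabilizer of a subset or of a partition, contrary to our assumption. Hence $M$ is primitive on $\{1,\dots,n\}$, and it does not contain $A_n$ because the action of $\Gam$ is faithful. Since $\Gam$ contains $T^{\lfloor n/5 \rfloor}$, Theorems~\ref{t:bound} and~\ref{t:maroti} give
$$ D(\Gam) \leq 100\, n^{\sqrt{n}}\, 60^{-\varepsilon\lfloor n/5 \rfloor} N .$$
As $60^{1/5} > 2$, this is at most $2^{-\delta n}N$ for large $n$. This proves (2).

It remains to prove (3). An \textbf{affine} group has prime power degree, and so $D(\Gam) = N$ by~\cite{rv}. The simple diagonal and twisted wreath types are covered by (1). For the \textbf{almost simple} type, let $p$ be a large prime and let $M$ be a maximal subgroup of $S_p$ containing $\AGL_1(\mathbb{F}_p)$. Then $M$ is primitive on $\{1,\dots,p\}$. It does not contain $A_p$, since it is proper and contains a $(p-1)$-cycle, which is odd. Hence (2) applies to the action of $S_p$ on $V = S_p/M$, and $D(S_p)/|V|$ tends to $0$ as $p \to \infty$.

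Finally, the action of $S_p$ on $V$ is primitive and not regular. The wreath product $\Gam = S_p \wr C_2$ therefore acts primitively on $V \times V$ (see~\cite[\S 2.7]{dm}), and this action is of \textbf{product} type. Its point stabilizers have order $2|M|^2$, and $\Gam$ contains $T^{2\lfloor p/5 \rfloor}$. By Theorems~\ref{t:bound} and~\ref{t:maroti} we get
$$ \frac{D(\Gam)}{|V|^2} \leq \left(100\, p^{\sqrt{p}}\, 60^{-\varepsilon\lfloor p/5 \rfloor}\right)^2 ,$$
which also tends to $0$. This completes the proof.
\end{proof}

\begin{thebibliography}{OSSS05}

\bibitem[AB17]{ab}
K. Adiprasito and B. Benedetti, \emph{Subdivisions, shellability, and collapsibility of products}, Combinatorica, \textbf{37} (2017), p. 1--30.

\bibitem[BM12]{bm}
J. A. Barmak and E. G. Minian, \emph{Strong homotopy types, nerves and collapses}, Discrete and Computational Geometry, \textbf{47} (2012), p. 301--328.

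\bibitem[BMZ17]{bmz}
A. Bj\"orner, J. Matou\v{s}ek and G. M. Ziegler, \emph{Using Brouwer's fixed point theorem}, A Journey Through Discrete Mathematics, Springer (2017), arXiv:1409.7890.

\bibitem[B15]{black}
T. Black, \emph{Monotone properties of $k$-uniform hypergraphs are weakly evasive}, Proceedings of the Conference on Innovations in Theoretical Computer Science, ACM (2015).

\bibitem[DM96]{dm}
J. D. Dixon and B. Mortimer, \emph{Permutation groups}, Graduate Texts in Mathematics 163, Springer (1996).

\bibitem[I78]{illies}
N. Illies, \emph{A counterexample to the generalized Aanderaa--Rosenberg conjecture}, Information Processing Letters, \textbf{7} (1978), p. 154--155.

\bibitem[KSS84]{kss}
J. Kahn, M. Saks and D. Sturtevant, \emph{A topological approach to evasiveness}, Combinatorica, \textbf{4} (1984), p. 297--306.

\bibitem[KQS15]{kqs}
R. Kulkarni, Y. Qiao and X. Sun, \emph{Any monotone property of $3$-uniform hypergraphs is weakly evasive}, Theoretical Computer Science, \textbf{588} (2015), p. 16--23.

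\bibitem[LPS88]{lps}
M. W. Liebeck, C. E. Praeger and J. Saxl, \emph{On the O'Nan--Scott theorem for finite primitive permutation groups}, Journal of the Australian Mathematical Society, Series A, \textbf{44} (1988), p. 389--396.

\bibitem[L02]{lutz}
F. H. Lutz, \emph{Examples of $\mathbb{Z}$-acyclic and contractible vertex-homogeneous simplicial complexes}, Discrete and Computational Geometry, \textbf{27} (2002), p. 137--154.

\bibitem[M02]{maroti}
A. Mar\'oti, \emph{On the orders of primitive groups}, Journal of Algebra, \textbf{258} (2002), p. 631--640.

\bibitem[OSSS05]{osss}
R. O'Donnell, M. Saks, O. Schramm and R. A. Servedio, \emph{Every decision tree has an influential variable}, Proceedings of the 46th IEEE Symposium on Foundations of Computer Science (2005), p. 31--39.

\bibitem[RV76]{rv}
R. L. Rivest and J. Vuillemin, \emph{On recognizing graph properties from adjacency matrices}, Theoretical Computer Science, \textbf{3} (1976), p. 371--384.

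\bibitem[S80]{scott}
L. L. Scott, \emph{Representations in characteristic $p$}, The Santa Cruz Conference on Finite Groups, Proceedings of Symposia in Pure Mathematics, \textbf{37} (1980), p. 319--331.

\end{thebibliography}
\end{document}
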